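\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand\R{\mathbb{R}}
\newcommand\En{\mathcal{E}}
\newcommand\Oo{\mathcal{O}}
\newcommand\lto{\rightsquigarrow}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{hypo}{Assumption}

\title{Global controllability with optimal cost for the defocusing nonlinear Schr\"odinger equation on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cost of global internal control for the defocusing Schr\"odinger equation when the uncontrolled region carries a strictly convex function. Consider the cubic equation on a closed manifold of dimension $3$ and fix any $T_0>0$. Two states of energy at most $H$ are joined, in any time $T\geq T_0$, by a control of size $C\sqrt H/T$ in $C([0,T],H^1)$, with $C$ independent of $H$ and $T$. This bound is optimal, and no bilinear estimate is assumed. For $T$ above a threshold independent of the data, the same bound holds for finite energy weak solutions in every dimension and for every power, including the energy-supercritical ones. A Dirichlet boundary is then allowed.
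\end{abstract}

{\bf Key words.} Controllability, Control cost, Nonlinear Schr\"odinger equation, Supercritical nonlinearity, Virial identity

\vspace{0.2cm}{\bf AMS subject classifications.} 93B05, 93D15, 35Q55

\tableofcontents

\section*{Introduction}

Let $M$ be a smooth compact connected Riemannian manifold of dimension $d\geq1$, with or without boundary. Let $\omega\subset M$ be open and $p>1$. We consider
\begin{equation}\label{nls}
\left\{\begin{array}{rcll}
i\partial_tu+\Delta u&=&|u|^{p-1}u+g&\text{on }[0,T]\times M,\\
u&=&0&\text{on }[0,T]\times\partial M,\\
u(0)&=&u_0,&
\end{array}\right.
\end{equation}
with a control $g$ supported in $[0,T]\times\omega$. The size of a function in $\En=H^1_0\cap L^{p+1}$ is measured by
$$E(u)=\int_M\frac12|\nabla u|^2+\frac12|u|^2+\frac1{p+1}|u|^{p+1}.$$
A \emph{finite energy solution} is a weakly continuous map $u:[0,T]\to\En$ which solves \eqref{nls} in the sense of distributions. By the \emph{cubic case} we mean $d=3$, $p=3$, $\partial M=\emptyset$.

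The cubic case was treated by C.~Laurent \cite{L}, following the work of B.~Dehman, P.~G\'erard and G.~Lebeau on surfaces \cite{DGL}. He assumes geometric control, unique continuation and a bilinear Strichartz estimate. He proves that the ball of radius $R_0$ of $H^1$ is exactly controllable in some time $T(R_0)$, with controls bounded in $C([0,T],H^1)$ by some $C(R_0)$. Neither quantity is estimated, and he asks whether $T$ can be made independent of $R_0$. His examples are:
\begin{itemize}
\item[-] a flat torus $\mathbb T^3$, with $\omega$ a neighborhood of the faces of the fundamental box;
\item[-] $S^3$, with $\omega$ a neighborhood of $\{x_4=0\}$;
\item[-] $S^2\times S^1$, with $\omega$ a neighborhood of $(\{x_3=0\}\times S^1)\cup(S^2\times\{0\})$.
\end{itemize}
On these manifolds C.~Loyola \cite{Lo} has since shown that geometric control alone suffices, with $T$ and $C$ still depending on $R_0$. The closest quantitative result is due to K.~Le Balc'h and J.~Martin \cite{LM}. For the cubic equation on $\mathbb T^d$, $d\leq3$, under a geometric condition on $\omega$, they obtain exponential stabilization with constants independent of the data. This gives a control time which grows like $\log R_0$. On the circle, J.~Niu and S.~Xiang \cite{NX} recently proved global controllability of the cubic equation in arbitrarily small time.

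We find the exact relation between the time, the size of the control and the energy of the data. Our only hypothesis, Assumption \ref{convex} below, holds in the three examples.

\begin{theorem}\label{thm1}
In the cubic case, let Assumption \ref{convex} hold and let $T_0>0$. There is $C>0$ with the following property. For every $T\geq T_0$ and all $u_0,u_1\in H^1(M)$, there is $g\in C([0,T],H^1)$, supported in $[0,T]\times\omega$, such that the unique solution $u\in C([0,T],H^1)$ of \eqref{nls} satisfies $u(T)=u_1$ and
\begin{equation}\label{cost}
\sup_{0\leq t\leq T}\Big(E(u(t))+E(Tg(t))\Big)\leq C\big(E(u_0)+E(u_1)\big).
\end{equation}
In particular $\|g\|_{L^\infty([0,T],H^1)}\leq \dfrac{C'}T\sqrt{E(u_0)+E(u_1)}$.
\end{theorem}

So the time can be chosen independently of the data. Alternatively, the amplitude of the control can be prescribed, at the price of a time proportional to the square root of the energy. Both bounds are sharp, even for $\omega=M$.

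\begin{theorem}\label{thm2}
In the cubic case, there is $c>0$ such that the following holds for every $T>0$.
\begin{itemize}
\item[(i)] If $g\in C([0,T],H^1)$ steers $u_0$ to $0$, then $\sup_tE(Tg(t))\geq cE(u_0)$.
\item[(ii)] If every $u_0$ with $E(u_0)\leq H$ is steered to $0$ in time $T$ by a control with $\|g\|_{L^\infty([0,T],H^1)}\leq G$, then $GT\geq\sqrt H/2$.
\end{itemize}
\end{theorem}

Apart from the freedom in $T_0$, our proof uses no dispersive estimate and no Cauchy theory beyond compactness. It therefore covers all defocusing powers.

\begin{theorem}\label{thm3}
Let $d\geq1$ and $p>1$ be arbitrary, let $\partial M$ be empty or not, and let Assumption \ref{convex} hold. There are $T_*>0$ and $C>0$ with the following property. For every $T\geq T_*$ and all $u_0,u_1\in\En$, there are a control $g\in L^\infty([0,T],\En)$, supported in $[0,T]\times\omega$, and a finite energy solution $u$ of \eqref{nls}, such that $u(T)=u_1$ and \eqref{cost} holds.
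\end{theorem}

We know of no earlier exact controllability result in the energy space when $(d-2)p>d+2$, a range in which smooth solutions may blow up \cite{MRRS}. Nor do we know of a global one for the cubic equation on a general bounded domain of $\R^3$; see \cite{RZ} for local results at higher regularity. Theorem \ref{thm3} asserts that one solution reaches the target, and makes no claim of uniqueness.

Here is the hypothesis. We write $\nu$ for the outer normal.

\begin{hypo}\label{convex}
Convexity: there is a real $\psi\in C^\infty(M)$ whose Hessian is positive definite at every point of $M\setminus\omega$, and such that $\partial_\nu\psi\leq0$ on $\partial M$.
\end{hypo}

In Laurent's examples, take $\psi$ equal near $M\setminus\omega$ to $|x|^2$, to $-|x_4|$, and to $-|x_3|+y^2$ respectively. These are the weights with which he checks unique continuation \cite[Appendix B]{L}. On a smooth bounded domain of $\R^d$, the assumption holds if $\omega$ is a neighborhood of the closure of $\{x\in\partial M:(x-x_0)\cdot\nu>0\}$. Indeed, multiply $|x-x_0|^2$ by a cut-off with zero normal derivative. This is the multiplier condition of the linear theory \cite{Ma}.

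Three questions are not settled here. First, convexity is stronger than geometric control, and we do not know whether \eqref{cost} holds under geometric control alone. Second, outside the cubic case we cannot take $T_*$ arbitrarily small. Third, our bounds are sharp in terms of the energy. For the ball of radius $R_0$ of $H^1$ they only place the best value of $GT$ between $cR_0$ and $C(R_0+R_0^2)$.

\medskip
The main estimate is a decay inequality for the damping $g=-i\kappa\chi^2u$, uniform in the data and in the gain $\kappa$:
$$E(u(t))\leq C\big(e^{-c\kappa t}E(u_0)+\kappa^2\|u_0\|_{L^2}^2\big).$$
It comes from a virial identity with weight $e^{\lambda\psi}$. The use of convex weights and Morawetz multipliers, for which the defocusing term has a good sign, goes back in this problem to \cite{LM}. The algebra of the weight is that of \cite{EKPV}. The inequality is useful whenever the mass is small compared with the energy. This is automatic for large data, so the gain can be large. For small data we make it true by a linear control of the low frequencies, and we iterate in the manner of G.~Lebeau and L.~Robbiano \cite{LR}. This replaces the usual fixed point argument near $0$.

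To reach an arbitrary $T_0$ in the cubic case, it remains to cross a bounded range of energies quickly. We do so by sending fast waves along short geodesics tangent to the level sets of $\psi$. The regularization of the data, and the use of a wave packet to imprint a phase, follow the one-dimensional work \cite{NX}. The enlargement of the set of available forces is in the spirit of \cite{Sa}, and the progression along level sets in that of \cite{UV}.

\medskip
Throughout, $c$ and $C$ are positive constants which depend only on $M,\omega,p$ unless otherwise stated. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and product of $L^2$, and
$$f(u)=|u|^{p-1}u,\qquad\theta=\frac{p-1}{2(p+1)}.$$
The space $D_s$ is the domain of $(1-\Delta)^{s/2}$, so that $D_1=H^1_0$. The spectral projectors of $(1-\Delta)^{1/2}$ are $P_{\leq N}$ and $P_{>N}$.

We fix $\chi\in C^\infty(M,[0,1])$ with compact support in $\omega$, equal to $1$ wherever $\Hess\psi$ is not positive definite, and with $\partial_\nu\chi=0$. The last condition is obtained by composing any cut-off with a map close to the identity and constant along the normals near $\partial M$. Then
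\begin{equation}\label{hess}
\Hess\psi(X,X)\geq(c-C\chi^2)|X|^2.
\end{equation}
We set $I(u)=\int\chi^2(|\nabla u|^2+|u|^2)$. We often use that, for $\lambda\geq0$,
\begin{equation}\label{elem}
\begin{gathered}
E(\lambda v)\leq\max(\lambda^2,\lambda^{p+1})E(v),\qquad E(\chi^2v)\leq CE(v),\\
\|v\|^2\leq C\min\big(E(v),E(v)^{\frac2{p+1}}\big).
\end{gathered}
\end{equation}

\section{Some properties of the virial functional}

For real $m\in C^\infty(M)$ and $u\in H^1_0$, put
$$J_m(u)=\Im\int\bar u\,\nabla m\cdot\nabla u,\qquad Q_m(u)=\int2\Hess m(\nabla u,\nabla\bar u)-\tfrac12(\Delta^2m)|u|^2.$$

\begin{lemma}\label{virial}
If $u\in L^2_tD_2\cap H^1_tL^2$ solves $i\partial_tu+\Delta u=F$, then
$$\frac d{dt}J_m(u)=Q_m(u)-\int_{\partial M}\partial_\nu m\,|\partial_\nu u|^2+\Re\int\bar F\,(2\nabla m\cdot\nabla u+u\Delta m).$$
If $f(u)\in L^2$, the contribution of $F=f(u)$ to the last term is $2\theta\int(\Delta m)|u|^{p+1}$.
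\end{lemma}

\begin{proof}
One integration by parts gives $\frac d{dt}J_m=\Im\int\partial_t\bar u\,(2\nabla m\cdot\nabla u+u\Delta m)$, and we have $\partial_t\bar u=i(-\Delta\bar u+\bar F)$. Since $u=0$ on $\partial M$,
\begin{align*}
-2\Re\int\Delta\bar u\,\nabla m\cdot\nabla u&=\int2\Hess m(\nabla u,\nabla\bar u)-(\Delta m)|\nabla u|^2-\int_{\partial M}\partial_\nu m|\partial_\nu u|^2,\\
-\Re\int(\Delta\bar u)u\Delta m&=\int(\Delta m)|\nabla u|^2-\tfrac12(\Delta^2m)|u|^2.
\end{align*}
The last claim follows from $(p+1)\Re(\overline{f(u)}\nabla u)=\nabla|u|^{p+1}$.
\end{proof}

For $m=e^{\lambda\psi}$ with $\lambda>0$, the boundary term is nonnegative. The next lemma shows that $Q_m$ is coercive modulo $I$, although $\Delta^2m$ has no sign.

\begin{lemma}\label{coercive}
Let $m=e^{2\varphi}$ with $\varphi=\lambda\psi/2$. Set $z=e^\varphi u$ and $Sz=-i(2\nabla\varphi\cdot\nabla z+z\Delta\varphi)$. Then $J_m(u)=(Sz,z)$. There is $\lambda_0\geq1$ such that, for $\lambda\geq\lambda_0$ and $u\in H^1_0$,
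$$Q_m(u)\geq2\|Sz\|^2+c\lambda\|\nabla z\|^2+c\lambda^2\|z\|^2-e^{C\lambda}I(u).$$
In particular, for $\lambda=\lambda_0$ we have $Q_m(u)\geq c\|u\|_{H^1}^2-CI(u)$.
\end{lemma}

\begin{proof}
By density we may take $u$ smooth and supported in the interior. The operator $S$ is symmetric, and $J_m(u)=2J_\varphi(z)=(Sz,z)$. Differentiate this identity when $u$ moves in the direction $i\Delta u$. Then $z$ moves in the direction $Sz+i(\Delta+|\nabla\varphi|^2)z$. The computation of Lemma \ref{virial}, used on the right with $F=-|\nabla\varphi|^2z$, gives
$$Q_m(u)=2\|Sz\|^2+2Q_\varphi(z)+4\int\Hess\varphi(\nabla\varphi,\nabla\varphi)|z|^2.$$
By \eqref{hess},
$$Q_m(u)\geq2\|Sz\|^2+c\lambda\|\nabla z\|^2+c\lambda^3\|z\nabla\psi\|^2-C\lambda\|z\|^2-e^{C\lambda}I(u).$$
Taking the trace in \eqref{hess} and integrating by parts, we also get
$$c\|z\|^2\leq\int(\Delta\psi)|z|^2+C\|\chi z\|^2\leq2\|\nabla z\|\,\|z\nabla\psi\|+C\|\chi z\|^2.$$
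Hence $c\lambda^2\|z\|^2\leq\lambda\|\nabla z\|^2+\lambda^3\|z\nabla\psi\|^2+C\lambda^2\|\chi z\|^2$. This absorbs $C\lambda\|z\|^2$ for large $\lambda$.
\end{proof}

\section{Solutions with source and damping terms}

\subsection{Finite energy solutions}

Let $A(u)=-\Delta u+f(u)$, so that $E'(u)=A(u)+u$. Given $g_0\in C([0,T],\En)$, a continuous function $k(t)\geq0$ and $0<\varepsilon<1$, consider
\begin{equation}\label{visc}
\partial_tu=-(i+\varepsilon)A(u)-ig,\qquad g=g_0-ik(t)\chi^2u,\qquad u(0)=u_0\in\En.
\end{equation}

\begin{prop}\label{exist}
Equation \eqref{visc} has a solution $u^\varepsilon\in L^\infty([0,T],\En)$ with $\partial_tu^\varepsilon$, $\Delta u^\varepsilon$ and $f(u^\varepsilon)$ in $L^2([0,T]\times M)$. It satisfies
\begin{equation}\label{laws}
\frac d{dt}\|u\|^2\leq2\Re(u,-ig),\qquad\frac d{dt}E(u)\leq-\varepsilon\|A(u)\|^2+\Re\langle E'(u),-ig\rangle.
\end{equation}
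Along a sequence $\varepsilon\to0$, $u^\varepsilon$ converges in $C([0,T],L^2)$ to a finite energy solution $u$ of \eqref{nls} with $g=g_0-ik\chi^2u$. Moreover $E(u(t))\leq\liminf E(u^\varepsilon(t))$ for every $t$. If $k=0$, then
\begin{equation}\label{apriori}
\sup_tE(u(t))\leq C\big(E(u_0)+\sup_tE(Tg(t))\big).
\end{equation}
\end{prop}

\begin{proof}
We use the Galerkin scheme $\partial_tu_n=-P_{\leq n}\big((i+\varepsilon)A(u_n)+ig\big)$, with data converging to $u_0$ in $\En$. The mass and energy identities bound $u_n$ in $L^\infty\En$, and $P_{\leq n}A(u_n)$ in $L^2L^2$, by constants which depend on $\varepsilon$. A subsequence converges in $C([0,T],L^2)$, hence in $C([0,T],L^q)$ for $q<p+1$. Its limit solves \eqref{visc}, with $A(u)$ and $\partial_tu$ in $L^2L^2$.

Testing $A(u)$ against $\min(|u|,R)^{p-1}u$ and letting $R\to\infty$ gives $\|f(u)\|\leq\|A(u)\|$. So $f(u)$ and $\Delta u$ belong separately to $L^2L^2$. Since $E$ is convex, $E(u(t))$ is absolutely continuous with derivative $\Re(E'(u),\partial_tu)$, by \cite[Lemme 3.3]{Br}. This yields \eqref{laws}.

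Young's inequality gives $T|\langle E'(u),g\rangle|\leq C(E(u)+E(Tg))$. By Gronwall's lemma, $u^\varepsilon$ is bounded in $L^\infty\En$ uniformly in $\varepsilon$, and \eqref{apriori} holds when $k=0$. Also $\varepsilon\int\|A(u^\varepsilon)\|^2dt$ is bounded, so $\varepsilon A(u^\varepsilon)\to0$ in $L^2L^2$. The same compactness argument lets $\varepsilon$ tend to $0$.
\end{proof}

\subsection{The cubic case}

The following statement is used only for Theorems \ref{thm1} and \ref{thm2}. It is proved in the Appendix, without Assumption \ref{convex}. Let $X_\tau$ be the space of $u\in C([0,\tau],H^1)$ for which
$$\|u\|_{X_\tau}=\|u(0)\|_{H^1}+\|(i\partial_t+\Delta)u\|_{L^1([0,\tau],H^1)}<\infty.$$

\begin{prop}\label{cauchy}
In the cubic case, for $0<\tau\leq1$,
\begin{equation}\label{tri}
\|u_1\bar u_2u_3\|_{L^1([0,\tau],H^1)}\leq C\tau^{1/4}\|u_1\|_{X_\tau}\|u_2\|_{X_\tau}\|u_3\|_{X_\tau}.
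\end{equation}
For $u_0\in H^1$ and $g\in L^\infty([0,T],H^1)$, equation \eqref{nls} has exactly one finite energy solution. It belongs to $X_T$ and depends continuously on $(u_0,g)\in H^1\times L^1H^1$. It satisfies $\frac d{dt}E(u)=\Re\langle E'(u),-ig\rangle$, and therefore \eqref{apriori}.
\end{prop}

\section{Stabilization}

\begin{prop}\label{stab}
Let $u_0\in\En$, $\kappa>0$ and $\ell\geq2$. There are a continuous function $k:[0,\ell/\kappa]\to[0,\kappa]$, vanishing at both ends, and a finite energy solution of \eqref{nls} with $g=-ik(t)\chi^2u$, such that
$$\sup_tE(u(t))\leq C\big(E(u_0)+\kappa^2\|u_0\|^2\big),\qquad E(u(\ell/\kappa))\leq C\big(e^{-c\ell}E(u_0)+\kappa^2\|u_0\|^2\big).$$
The constants do not depend on $u_0$, $\kappa$ or $\ell$.
\end{prop}

\begin{proof}
Take $k=\kappa$ on $[1/\kappa,(\ell-1)/\kappa]$, and $k$ affine on the two remaining intervals. It is enough to prove the estimates for the solution of \eqref{visc} with $g_0=0$ and $\varepsilon$ small. Put $e(u)=|\nabla u|^2+|u|^2+|u|^{p+1}$. By \eqref{laws},
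\begin{equation}\label{damp}
\frac d{dt}\|u\|^2\leq-2k\|\chi u\|^2,\qquad\frac{dE}{dt}\leq-\varepsilon\|A(u)\|^2-k\int\chi^2e(u)+\frac k2\int\Delta(\chi^2)|u|^2.
\end{equation}
Thus the mass does not increase, and $E'\leq CkE$. On the first and last intervals $E$ is therefore multiplied by at most $C$.

On the middle interval let $J=J_m(u)$ with $m=e^{\lambda_0\psi}$. By \eqref{hess}, $\Delta m\geq c-C\chi^2$. We apply Lemma \ref{virial} with $F=f(u)-i\kappa\chi^2u-i\varepsilon A(u)$, and then Lemma \ref{coercive}:
$$\frac{dJ}{dt}\geq c_1E-C_1\int\chi^2e(u)-C_1\kappa^2\|\chi u\|^2-C_1\varepsilon\|A(u)\|\sqrt E.$$
Consider
$$Y=E+K(1+\kappa^2)\|u\|^2-\beta\kappa J.$$
Since $|J|\leq C\|u\|\sqrt E$, we can fix $\beta\leq1/C_1$ so small that $|\beta\kappa J|\leq\frac12(E+\kappa^2\|u\|^2)$. The function $\Delta(\chi^2)$ vanishes wherever $\chi$ does. By compactness we can then fix $K\geq1$ such that $\Delta(\chi^2)\leq\beta c_1/2+2K\chi^2$. With these choices, $Y$ is comparable to $E+\kappa^2\|u\|^2$, uniformly in $\kappa$.

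In the derivative of $Y$, all the terms containing $\chi$ are absorbed by the dissipation in \eqref{damp}. Using $\|u\|^2\leq2E$, we are left with
$$\frac{dY}{dt}\leq-\frac{\beta c_1}2\kappa E-\varepsilon\|A(u)\|^2+\kappa\varepsilon\|A(u)\|\sqrt E\leq-\frac{\beta c_1}4\kappa E,$$
provided $\varepsilon\kappa\leq\beta c_1$. As $Y\leq C(E+\kappa^2\|u_0\|^2)$, it follows that $Y'\leq-c\kappa Y+C\kappa^3\|u_0\|^2$. Integration gives both estimates.
\end{proof}

\begin{corollary}\label{halve}
There are $\ell\geq2$ and $c_0>0$ with the following property. Suppose that $E(u_0)\leq H$ and
$$0<\kappa\leq\kappa(H):=c_0\max(1,H^\theta).$$
Then the solution of Proposition \ref{stab} satisfies $E(u(t))\leq CH$ and $E(u(\ell/\kappa))\leq H/2$.
\end{corollary}

\begin{proof}
By \eqref{elem}, $\kappa^2\|u_0\|^2\leq Cc_0^2H$. Take $c_0$ small and $\ell$ large.
\end{proof}

\section{Control of the linear equation}

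We need a bound for the cost of fast controls which also holds in strong norms. In $L^2$, sharper bounds are known \cite{Mi}. The regularity argument is that of \cite{DL,EZ}. Fix a nonzero $\eta\in C_c^\infty(]0,1[,[0,1])$. For $0<\tau\leq1$ put
$$\Gamma(v)=\int\eta(t/\tau)\,I(e^{it\Delta}v)\,dt.$$

\subsection{Observability}

\begin{prop}\label{obs}
For $v\in H^1_0$ and $0<\tau\leq1$,
\begin{equation}\label{obs12}
\tau\|v\|_{H^1}^2\leq C\Gamma(v)+C\tau^{-1}\|v\|^2,\qquad\|v\|_{H^1}^2\leq e^{C/\tau^2}\Gamma(v).
\end{equation}
\end{prop}

\begin{proof}
We may assume $v\in D_2$ and $\|v\|=1$. Let $u=e^{it\Delta}v$ and $V(t)=\int e^{\lambda\psi}|u|^2$. In the notation of Lemma \ref{coercive}, $V'=2(Sz,z)$ and $V''\geq2Q_m(u)$.

For $\lambda=\lambda_0$ we get $V''\geq c\|v\|_{H^1}^2-CI(u)$. Multiplying by $\eta(t/\tau)$ and integrating twice by parts gives the first inequality.

For $\lambda\geq\lambda_0$, we have $(V')^2\leq4\|Sz\|^2V$ and $|\log V|\leq C\lambda$. Hence $(\log V)''\geq c\lambda^2-e^{C\lambda}I(u)$. The same integration gives
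$$c\lambda^2\tau-C\lambda/\tau\leq e^{C\lambda}\Gamma(v).$$
Take $\lambda$ equal to a large multiple of $\tau^{-2}$. Then $\|v\|^2=1\leq e^{C/\tau^2}\Gamma(v)$, and the first inequality yields the second.
\end{proof}

\subsection{Construction of the controls}

\begin{prop}\label{lin}
Let $0<\tau\leq1$. The controls below depend linearly on $y$, are supported in $]0,\tau[\times\supp\chi$, and belong to $C([0,\tau],H^1_0)$.
\begin{itemize}
\item[(i)] If $y=P_{\leq N}y$, there is $g\in C([0,\tau],\En)$ with $y-i\int_0^\tau e^{-it\Delta}g\,dt=0$ and
$$\|g\|_{L^\infty H^1}+N^{-2d}\|g\|_{L^\infty L^\infty}\leq e^{C/\tau^2}\|y\|_{H^1}.$$
\item[(ii)] Let $N=C_0/\tau$ with $C_0$ a large constant. For every $y\in H^1_0$ there is $g$ with $P_{>N}\big(y-i\int_0^\tau e^{-it\Delta}g\,dt\big)=0$ and $\|g\|_{L^\infty H^1}\leq C\tau^{-1}\|y\|_{H^1}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal Bv=-\operatorname{div}(\chi^2\nabla v)+\chi^2v$. This operator maps $D_1$ to $D_{-1}$. For $k\geq1$ it maps $D_{2k+1}$ to $H^{2k-1}\cap H^1_0$, because $\partial_\nu\chi=0$. The operator
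$$\Lambda=\int\eta(t/\tau)e^{-it\Delta}\mathcal Be^{it\Delta}\,dt:D_1\to D_{-1}$$
has quadratic form $\Gamma$. By \eqref{obs12} it is invertible, and $\|\Lambda^{-1}\|\leq e^{C/\tau^2}$.

The conjugate $\Lambda_s=e^{is\Delta}\Lambda e^{-is\Delta}$ is obtained by translating $\eta$. It is therefore smooth in $s$, with $\|\partial_s^j\Lambda_s\|\leq C_j\tau^{1-j}$. Differentiating the identity $e^{is\Delta}\Lambda^{-1}y=\Lambda_s^{-1}e^{is\Delta}y$ $k$ times gives
$$\|\Lambda^{-1}y\|_{D_{2k+1}}\leq e^{C_k/\tau^2}\|y\|_{D_{2k-1}}.$$
Now (i) holds with $g=-i\eta(t/\tau)\mathcal Be^{it\Delta}\Lambda^{-1}y$. We use $k=1$ for the $H^1$ bound and $k=d$ for the $L^\infty$ bound.

For (ii), replace $y$ by $P_{>N}y$, and $\Lambda$ by $P_{>N}\Lambda P_{>N}$ acting on the range of $P_{>N}$. By the first inequality in \eqref{obs12}, its inverse has norm at most $C/\tau$. One differentiation in $s$ gives
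$$\|\Lambda^{-1}y\|_{D_3}\leq C\tau^{-1}\|y\|_{D_1}+C\tau^{-2}\|y\|_{D_{-1}}\leq C\tau^{-1}\|y\|_{D_1}.$$
We define $g$ by the same formula.
\end{proof}

\section{Control of the nonlinear equation}

\subsection{Control near zero}

Put $\alpha=\min\big(\frac\theta{2d+2},\frac1{p+2}\big)$.

\begin{lemma}\label{step}
There are $\sigma_*>0$ and $C_2>0$ with the following property. Suppose that $E(u_0)\leq H\leq\sigma\leq\sigma_*$, and let $\tau=C_2|\log\sigma|^{-1/2}$. There are a control supported in $\omega$ and a finite energy solution on $[0,2\tau]$ such that
$$E(u(2\tau))\leq\sigma^{\alpha/2}H,\qquad E(u(t))+E(g(t))\leq\sigma^{-1/2}H.$$
\end{lemma}

\begin{proof}
Let $N=\sigma^{-\alpha}$. Choose $C_2$ so that the constant $e^{C/\tau^2}$ of Proposition \ref{lin} is at most $N^{1/8}$. For $\sigma_*$ small we have $\tau\leq1$.

On $[0,\tau]$ we use the control of Proposition \ref{lin}(i) for $y=P_{\leq N}u_0$. Since $H^{(p+1)/2}\leq\sigma^{\theta(p+1)}H$,
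$$\int|g|^{p+1}\leq C(N^{2d+1}\sigma^\theta)^{p+1}H\leq CH.$$
Hence $E(g)\leq CN^{1/4}H$, and \eqref{apriori} gives $E(u)\leq CN^{1/4}H$. In particular
$$\|f(u)\|_{L^1}\leq C(N^{1/4}H)^{\frac p{p+1}}\leq CN^{1/4}\sigma^\theta\sqrt H.$$
By the choice of $g$, Duhamel's formula reads
$$P_{\leq N}u(\tau)=-i\int_0^\tau e^{i(\tau-t)\Delta}P_{\leq N}f(u)\,dt.$$
By Sobolev embedding, $P_{\leq N}$ maps $L^1$ to $L^2$ with norm at most $CN^d$. So
$$\|P_{\leq N}u(\tau)\|\leq CN^{d+1/4}\sigma^\theta\sqrt H\leq CN^{-1}\sqrt H.$$
The energy bound gives $\|P_{>N}u(\tau)\|\leq CN^{-7/8}\sqrt H$. Altogether $\|u(\tau)\|^2\leq CN^{-7/4}H$.

On $[\tau,2\tau]$ we apply Proposition \ref{stab} with $\kappa=N^{1/2}$ and $\ell=\kappa\tau$. For $\sigma_*$ small, $\ell\geq2$ and
$$E(u(2\tau))\leq C\big(e^{-c\kappa\tau}N^{1/4}+N^{-3/4}\big)H\leq N^{-1/2}H.$$
During this phase, $E(u)+E(g)\leq C\kappa^{p+1}N^{1/4}H$. For $\sigma_*$ small this is at most $N^{(p+2)/2}H\leq\sigma^{-1/2}H$.
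\end{proof}

\begin{prop}\label{local}
For every $T>0$ there are $\delta>0$ and $C_T$ with the following property. If $E(u_0)\leq\delta$, there are a control supported in $\omega$ and a finite energy solution with $u(T)=0$ and $E(u(t))+E(g(t))\leq C_TE(u_0)$.
\end{prop}

\begin{proof}
Let $\sigma_0=\delta\leq\sigma_*$ and $\sigma_{j+1}=\sigma_j^{1+\alpha/2}$. Put $H_j=E(u_0)\sigma_j/\delta\leq\sigma_j$. We apply Lemma \ref{step} successively with the pairs $(H_j,\sigma_j)$. The durations form a geometric series, whose sum is less than $T$ if $\delta$ is small. During step $j$,
$$E(u)+E(g)\leq\delta^{-1}\sigma_j^{1/2}E(u_0),$$
which tends to $0$. So $u$ and $g$ tend to $0$ in $\En$ at the end of the process. We extend both by $0$.
\end{proof}

\subsection{Global control}\label{global}

\begin{proof}[Proof of Theorem \ref{thm3}]
If $(u,g)$ solves \eqref{nls}, so does $(\bar u(T-t),\bar g(T-t))$. It is therefore enough to steer $u_0\neq0$ to $0$ within time $T/2$, with $E(u)+E(Tg)\leq CE(u_0)$.

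Let $\delta$ be given by Proposition \ref{local} for the time $1$, and let $T\geq1$. Put
$$H_j=2^{-j}E(u_0),\qquad\kappa_j=\min\Big(\kappa(H_j),\ \frac KT\,2^{\frac j{p+1}}\Big),$$
where $K\geq1$ is chosen below. Let $n$ be the first integer such that $H_n\leq\delta$ and $2^n\geq T^{p+1}$. We apply Corollary \ref{halve} with $(H_j,\kappa_j)$ for $j=0,\dots,n-1$. During step $j$ we have $E(u)\leq CH_j$, and \eqref{elem} gives
$$E(Tg)\leq CK^{p+1}2^jH_j=CK^{p+1}E(u_0).$$
The total duration is
$$\sum_{j<n}\frac\ell{\kappa_j}\leq\frac{CT}K+\sum_{j<n}\frac\ell{\kappa(H_j)}.$$
In the last sum, the terms with $H_j\geq1$ are dominated by a geometric series. The number of terms with $\delta<H_j<1$ is bounded. The remaining terms satisfy $2^j<T^{p+1}$, so there are at most $C(1+\log T)$ of them. Fix $K$ so that the duration is at most $T/4+C(1+\log T)$. This is less than $T/2-1$ for $T\geq T_*$, with $T_*$ independent of $u_0$.

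We finish with Proposition \ref{local} in time $1$. There $E(Tg)\leq CT^{p+1}H_n\leq CE(u_0)$.
\end{proof}

In the cubic case, all these solutions are continuous in $H^1$ by Proposition \ref{cauchy}. The control is then continuous on each step and vanishes at the junctions. It tends to $0$ in $H^1$ where the steps accumulate. Hence $g\in C([0,T],H^1)$, and Theorem \ref{thm1} is proved for $T\geq T_*$.

\section{Control in short time in the cubic case}

In this section $d=p=3$ and $\partial M=\emptyset$.

\begin{prop}\label{bounded}
Let $R,T,\delta>0$. There is $G$ such that every $u_0$ with $E(u_0)\leq R$ is steered, in a time at most $T$, to a state of energy at most $\delta$. The control is continuous with values in $H^1$, is bounded there by $G$, is supported in $\omega$, and vanishes at both ends.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}, assuming Proposition \ref{bounded}]
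Only $T_0\leq T\leq T_*$ is left. It suffices to steer $u_0$ to $0$ within time $T_0/2$, with $E(u)+E(g)\leq CE(u_0)$ and $C$ depending on $T_0$.

Let $\delta$ be given by Proposition \ref{local} for the time $T_0/6$. We may assume $E(u_0)>\delta$. Halve the energy as in Section \ref{global}, with $\kappa_j=\min(\kappa(H_j),K2^{j/4})$, until $H_j\leq R$. This takes a time at most $C(R^{-\theta}+K^{-1})$, which is less than $T_0/6$ for $R$ and $K$ large. Next apply Proposition \ref{bounded} in time $T_0/6$. By \eqref{apriori}, $E(u)+E(g)\leq C\leq C\delta^{-1}E(u_0)$ during this step. Proposition \ref{local} concludes.
\end{proof}

\subsection{Reduction to smooth states}

For $u,u'\in C^\infty(M)$ we write $u\lto u'$ if the following holds. For every $\varepsilon>0$, some $g\in C_c^\infty(]0,\tau[\times\omega)$ with $\tau<\varepsilon$ steers $u$ to within $\varepsilon$ of $u'$ in $H^1$.

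By the continuity of the flow, this relation is transitive. More generally, suppose that for each $h>0$ a chain of such relations and of free evolutions leads from $u$ to $u_h$. If the total duration of the free evolutions tends to $0$, and $u_h\to u'$ in $H^1$ as $h\to0$, then $u\lto u'$.

Let $\Oo$ be the union of the open sets $U$ such that $u\lto u+v$ for all $u\in C^\infty(M)$ and $v\in C_c^\infty(U)$. By a partition of unity, $\Oo$ itself has this property. It contains $\omega$: use $g=i\tau^{-1}\eta(t/\tau)v/\int\eta$, and let $\tau\to0$ with the help of \eqref{tri}.

\begin{prop}\label{all}
We have $\Oo=M$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{bounded}, assuming Proposition \ref{all}]
Let $\tau\leq T/2$ be small and $N=C_0/\tau$. To $u\in X_\tau$ associate
$$y(u)=u_0-i\int_0^\tau e^{-it\Delta}|u|^2u\,dt,$$
and the control $g(u)$ given for $y(u)$ by Proposition \ref{lin}(ii). Then $\|g(u)\|_{L^1H^1}\leq C\|y(u)\|_{H^1}$, with $C$ independent of $\tau$. Let $\Phi(u)$ solve $(i\partial_t+\Delta)\Phi=|u|^2u+g(u)$ with datum $u_0$. By \eqref{tri}, $\Phi$ is a contraction on a ball of radius $C\sqrt R$ in $X_\tau$, provided $\tau^{1/4}R$ is small. Its fixed point satisfies $P_{>N}u(\tau)=0$.

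So, with bounded controls, all the data are steered into a closed ball $\mathcal K$ of the range of $P_{\leq N}$. This is a compact set of smooth functions. Each $v\in\mathcal K$ satisfies $v\lto0$ by Proposition \ref{all}. A control which steers $v$ into $\{E<\delta\}$ in a time less than $T/2$ does the same for a neighborhood of $v$. Finitely many such neighborhoods cover $\mathcal K$.
\end{proof}

We prove Proposition \ref{all} by contradiction. Let $x_0$ be a maximum point of $\psi$ on the compact set $M\setminus\Oo\subset M\setminus\omega$. Since $d=3$, there are orthonormal vectors $e_1,e_2$ in $\ker d\psi(x_0)$. Along the geodesics which they generate, $\psi$ has a strict local minimum at $x_0$. So for some $\ell>0$,
\begin{equation}\label{exit}
\exp_{x_0}(\sigma e_i)\in\Oo\qquad\text{for }0<|\sigma|\leq\ell,\ i=1,2.
\end{equation}
Take Fermi coordinates $(r,y_1,y_2)$, centered at $x_0$, around a surface normal to $e_1$. Thus $r$ is the signed distance to the surface, and we arrange $\nabla y_1(x_0)=e_2$. After reducing $\ell$, the coordinates are defined for $|r|,|y|\leq\ell$. Write the volume form as $\mu\,dr\,dy$, so that $\Delta r=\partial_r\log\mu$.

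We use two constructions of weakly nonlinear geometric optics, of the kind studied in \cite{CDS}. Both are justified by the next lemma. Put $\|v\|_h=\|v\|+h^2\|\Delta v\|$, so that $\|v\|_{H^1}\leq Ch^{-1}\|v\|_h$.

\begin{lemma}\label{wkb}
Let $U=U_h$ be smooth on a time interval of length $O(h)$. Suppose that, uniformly in time,
$$\sum_{j\leq2}h^j\|\nabla^jU\|_{L^\infty}=O(h^{-1/2}),\qquad\big\|(i\partial_t+\Delta)U-|U|^2U\big\|_h=o(1).$$
Let $u$ solve \eqref{nls} with $g=0$, with a smooth datum such that $\|u-U\|_h=o(h)$ initially. Then $u$ is smooth and $\|u-U\|_h=o(h)$ on the whole interval.
\end{lemma}

\begin{proof}
Sobolev embedding gives $\|vw\|_h\leq Ch^{-3/2}\|v\|_h\|w\|_h$. As long as $\|u-U\|_h\leq h$, it follows that $\||u|^2u-|U|^2U\|_h\leq Ch^{-1}\|u-U\|_h$. The group $e^{it\Delta}$ preserves $\|\cdot\|_h$, so Gronwall's lemma and a continuity argument apply. The solution remains bounded, hence smooth.
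\end{proof}

\subsection{Multiplication by a phase}

\begin{lemma}\label{phase}
Let $\zeta$ be real and smooth, equal to $1$ near $x_0$, with compact support in $\{|r|<\ell/2,\ |y|<\ell\}$. There is $\varrho>0$ such that
$$u\lto e^{-i\zeta\beta(y)^2/\mu}\,u$$
for every real $\beta\in C_c^\infty(\{|y|<\varrho\})$ and every $u\in C^\infty(M)$.
\end{lemma}

\begin{proof}
Take a real $a\in C_c^\infty(]-\ell,-\ell/2[)$ with $\int a^2=1$. For $0\leq s\leq s_*=3\ell/4$, put
$$K_s=\{r-2s\in\supp a,\ |y|\leq\varrho\}.$$
By \eqref{exit}, for small $\varrho$ the sets $K_0$, $K_{s_*}$ and $\{|r|\leq\ell,|y|\leq\varrho\}\cap\supp(1-\zeta)$ lie in $\Oo$.

With $t=hs$, we look for an approximate solution with finitely many harmonics,
$$U=\sum_{k=-1}^4\sum_nh^{k/2}U_{k,n}(s,x)e^{in(r-s)/h}.$$
Let $T_n=\partial_s+2n\partial_r+n\Delta r$. The terms of order $h^{k/2-1}$ in the equation give
\begin{equation}\label{casc}
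(n-n^2)U_{k+2,n}+iT_nU_{k,n}+\Delta U_{k-2,n}=\sum_{\substack{k_1+k_2+k_3=k-2\\n_1-n_2+n_3=n}}U_{k_1,n_1}\overline{U_{k_2,n_2}}U_{k_3,n_3}.
\end{equation}
At the first order we keep only $b=U_{-1,1}$, the solution of
$$iT_1b=|b|^2b,\qquad b(0)=\mu^{-1/2}a(r)\beta(y).$$
Along the $r$-lines this is an ordinary differential equation, and $|b|^2=a(r-2s)^2\beta^2/\mu$.

The right-hand side of \eqref{casc} involves only profiles of index at most $k$. For $n\notin\{0,1\}$, equation \eqref{casc} therefore defines $U_{k+2,n}$ from earlier profiles, starting with $U_{0,n}=U_{1,n}=0$. For $n\in\{0,1\}$ and $k\geq0$, it is a real-linear transport equation for $U_{k,n}$. We solve it with zero data, except that $U_{0,0}(0)=u$. In particular
$$i\partial_sU_{0,0}=2|b|^2U_{0,0}.$$
By induction, $U_{k,n}(s)$ is supported in $K_s$ for $n\neq0$, because each product in \eqref{casc} then contains a nonzero harmonic. So $U$ is defined on all of $M$. Since \eqref{casc} holds for $k\leq2$, the residual is $O(h^{1/2})$ in $\|\cdot\|_h$.

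At $s=0$, $U-u$ is supported in $K_0\subset\Oo$, so $u\lto U(0)$. At $s=s_*$, $U$ is the sum of $e^{-iV}u$, of a function supported in $K_{s_*}\subset\Oo$, and of a term $O(h^{1/2})$ in $C^\infty$. Here $V=2\int_0^{s_*}|b|^2ds$. Lemma \ref{wkb} gives $u\lto e^{-iV}u$.

Finally $V=\beta^2/\mu$ for $|r|\leq\ell/2$, and $e^{-i\zeta V}u-e^{-iV}u\in C_c^\infty(\Oo)$. Hence $u\lto e^{-i\zeta V}u$, which is the claim.
\end{proof}

\subsection{Addition of a function}

The idea is to send a second wave in the direction $e_2$, and to diffract a small part of it to frequency zero with the help of Lemma \ref{phase}.

Let $\phi$ solve $\partial_s\phi+|\nabla\phi|^2=0$ near $(0,x_0)$, with $\phi(0)=y_1$. For $|n|\leq8$, the function $\phi_n(s,x)=n\phi(ns,x)$ solves the same equation with datum $ny_1$. Its rays are $X_n(s,x)=\exp_x(2ns\nabla y_1(x))$. For $\Phi=\phi_{n_1}-\phi_{n_2}+\phi_{n_3}$, we have at $(0,x_0)$
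$$\partial_s\Phi+|\nabla\Phi|^2=2(n_2-n_1)(n_2-n_3).$$
Call the triple \emph{resonant} if $n_2\in\{n_1,n_3\}$. In that case $\Phi$ is identically equal to $\phi_{n_3}$ or to $\phi_{n_1}$. For the other triples, $\partial_s\Phi+|\nabla\Phi|^2$ does not vanish in a fixed neighborhood of $(0,x_0)$.

By \eqref{exit}, we can choose $s_1>0$ and then a small ball $B\ni x_0$ with two properties. The rays issued from $\overline B$ stay in this neighborhood for $|s|\leq s_1$, and
\begin{equation}\label{rays}
X_n(\pm s_1,\overline B)\subset\Oo\qquad\text{for }1\leq|n|\leq8.
\end{equation}
A \emph{wave train at time $s$} is a family of smooth functions
$$\sum_{|n|\leq8}c_ne^{i\phi_n(s)/h}+o(h),$$
where the remainder is measured in $\|\cdot\|_h$. We require that $c_n=O(h^{-1/6})$ in $C^\infty(M)$, and that $\supp c_n\subset X_n(s,\overline B)$ for $n\neq0$. Put $\mathcal T_n=\partial_s+2\nabla\phi_n\cdot\nabla+\Delta\phi_n$.

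\begin{lemma}\label{train}
Let $-s_1\leq s<s'\leq s_1$. The free evolution from time $hs$ to time $hs'$ sends a wave train at time $s$ to a wave train at time $s'$. The new amplitudes are those given by $\mathcal T_nc_n=0$, up to $O(h^{1/2})$ in $C^\infty$. An amplitude which is zero remains zero.
\end{lemma}

\begin{proof}
Extend $c_n$ by $\mathcal T_nc_n=0$, and set
$$U=\sum_n(c_n+hd_n)e^{i\phi_n/h}-h^2\sum_{\text{nonresonant}}\frac{c_{n_1}\bar c_{n_2}c_{n_3}}{\partial_s\Phi+|\nabla\Phi|^2}\,e^{i\Phi/h}.$$
Here $d_n$ vanishes initially and solves
$$i\mathcal T_nd_n=-\Delta c_n+\Big(2\sum_m|c_m|^2-|c_n|^2\Big)c_n.$$
Thus $d_n=O(h^{-1/2})$ in $C^\infty$, and it is supported on the same rays as $c_n$. Every nonresonant product contains a nonzero harmonic, so it is supported where the denominator does not vanish. The second sum is $O(h^{3/2})$ in $\|\cdot\|_h$.

By construction, the terms $\Delta c_n$ and all the products of three amplitudes $c_n$ cancel in the equation. The largest remaining terms are products of two $c$'s with one $hd$, and they are $O(h^{1/6})$. Lemma \ref{wkb} applies.
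\end{proof}

\begin{proof}[Proof of Proposition \ref{all}]
Fix $\zeta$ as in Lemma \ref{phase}, supported in $B$. Fix a real $\xi\in C_c^\infty(\{|y|<\varrho\})$ equal to $1$ near $0$. Put $w=\zeta\xi^2/\mu$, which is positive near $x_0$. Let $u\in C^\infty(M)$ and $v\in C_c^\infty(B)$.

Let $c_1$ solve $\mathcal T_1c_1=0$ with $c_1(0)=h^{-1/6}v$. By \eqref{rays},
$$u\lto u+c_1(-s_1)e^{i\phi_1(-s_1)/h}.$$
By Lemma \ref{train}, a free evolution of duration $hs_1$ turns this state into $c_0'+c_1'e^{iy_1/h}+o(h)$, where
$$c_0'=u+O(h^{1/2}),\qquad c_1'=h^{-1/6}v+O(h^{1/2})\qquad\text{in }C^\infty.$$
For this fixed $h$, apply Lemma \ref{phase} with $\beta=\sqrt2\,h^{1/12}\xi(y)\cos(y_1/2h)$. The state is multiplied by $e^{-iV}$, with
$$V=h^{1/6}w\,\big(1+\cos(y_1/h)\big).$$
This multiplication is bounded for $\|\cdot\|_h$, uniformly in $h$. Replacing $e^{-iV}$ by its Taylor polynomial of degree $7$ costs $O(h^{8/6-1/6})=o(h)$. The result is therefore a wave train at time $0$, with harmonics $-7\leq n\leq8$. Its amplitude of index $0$ is
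$$u-\tfrac i2wv+O(h^{1/6})\qquad\text{in }C^\infty.$$
Let it evolve freely for another time $hs_1$. By Lemma \ref{train} and \eqref{rays}, all the nonzero harmonics are now supported in $\Oo$, and we subtract them. What is left tends to $u-\frac i2wv$ in $H^1$.

So $u\lto u-\frac i2wv$ for all $u\in C^\infty(M)$ and $v\in C_c^\infty(B)$. This means that $B\cap\{w>0\}\subset\Oo$, which contradicts $x_0\notin\Oo$.
\end{proof}

\section{Optimality of the cost}

\begin{proof}[Proof of Theorem \ref{thm2}]
Statement (i) is \eqref{apriori} applied to $\bar u(T-t)$, which starts from $0$.

For (ii), let $u_{0,n}$ be eigenfunctions with eigenvalues tending to infinity, normalized by $\|u_{0,n}\|_{H^1}^2=H$. They tend to $0$ weakly in $H^1$ and strongly in $L^4$. So $E(u_{0,n})\leq H$ for large $n$. Let $g_n$ be corresponding controls and $u_n$ the solutions.

By \eqref{apriori} and compactness, we may assume that $g_n\rightharpoonup g$ weakly-$*$ in $L^\infty H^1$. We may also assume that $u_n\to u$ in $C([0,T],L^4)$, with $u_n$ bounded in $L^\infty H^1$. The limit is a finite energy solution with source $g$, and $u(0)=u(T)=0$. By Proposition \ref{cauchy}, it is continuous in $H^1$ and satisfies the energy identity.

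Put $r_n=u_n-u$. Since $u([0,T])$ is compact in $H^1$, we have, uniformly in $t$,
$$E(u_n(t))-E(u(t))=\tfrac12\|r_n(t)\|_{H^1}^2+o(1).$$
Moreover $|u_n|^2u_n\to|u|^2u$ in $C([0,T],L^{4/3})$. Subtracting the two energy identities on $[t,T]$ therefore gives, uniformly in $t$,
$$\tfrac12\|r_n(t)\|_{H^1}^2=-\int_t^T\Re(r_n,-ig_n)_{H^1}\,dt'+o(1).$$
Hence $m_n=\sup_t\|r_n(t)\|_{H^1}$ satisfies $m_n^2\leq2GTm_n+o(1)$. As $m_n\geq\sqrt H$, we conclude that $\sqrt H\leq2GT$.
\end{proof}

\appendix
\section{A trilinear estimate}

We prove Proposition \ref{cauchy} on an arbitrary closed manifold of dimension $3$. Let $P=(1-\Delta)^{1/2}$. The numbers $L,N,N_j$ are dyadic, and \emph{frequency $N$} means that the spectrum for $P$ lies in $[N,2N[$. We use two known results.
\begin{itemize}
\item[-] If $v$ has frequency $N$, then $\|e^{it\Delta}v\|_{L^2(I,L^6)}\leq C\|v\|$ on every interval $I$ of length $1/N$. This is \cite[Proposition 2.9]{BGT}.
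\item[-] If the spectrum of $v$ lies in $[\lambda,\lambda+1]$, and $B$ is a ball of radius $\rho\geq c/\lambda$, then $\|v\|_{L^2(B)}^2\leq C\rho\|v\|^2$. This is what is shown in the proof of \cite[(4.1)]{So}.
\end{itemize}

Let $u$ be a solution of the linear equation, of frequency $L$, and set
$$a(t)=\|u\|_{L^6}+L^{-2}\|\Delta u\|_{L^6}.$$
The first result and Sobolev embedding give, for $\tau\leq1$,
\begin{equation}\label{a}
\|a\|_{L^2(0,\tau)}\leq C\min\big((1+\tau L)^{1/2},\tau^{1/2}L\big)\|u(0)\|\leq C\tau^{1/4}L^{1/2}\|u(0)\|.
\end{equation}
Cover $M$ by balls $B$ of radius $c/L$ whose doubles have bounded overlap. Put $|u|_*=|u|+L^{-1}|\nabla u|$. Interior elliptic estimates and the embedding $W^{2,6}\subset C^1$, rescaled to these balls, give
\begin{equation}\label{balls}
\sum_B\sup_B|u|_*^6\leq CL^3a^6.
\end{equation}
In particular,
\begin{equation}\label{sup}
\big\||u|_*\big\|_{L^2([0,\tau],L^\infty)}\leq C\tau^{1/4}\|u(0)\|_{H^1}.
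\end{equation}

\begin{lemma}\label{bil}
Let $u$ be as above. Let $v$ be a linear solution with spectrum in $[N,\infty[$, where $N\geq L$. With $\gamma(L,N)=(L/N+1/L)^{1/6}$,
$$\big\|\,|u||\nabla v|+|\nabla u||v|+N|u||v|\,\big\|_{L^2([0,1]\times M)}\leq C\gamma(L,N)\|u(0)\|_{H^1}\|v(0)\|_{H^1}.$$
\end{lemma}

\begin{proof}
We use orthogonality in time, as in \cite{HTT}. Split $v=\sum v_k$, where $v_k$ has spectrum for $P^2$ in $[kL^2,(k+1)L^2[$. Multiply by a Schwartz function of $t$ which is at least $1$ on $[0,1]$ and has compactly supported Fourier transform. The time frequencies of $u$ are $O(L^2)$. So the products $u\nabla v_k$ are almost orthogonal in $L^2(\R\times M)$, and the same holds for $v_k\nabla u$ and for $uv_k$. It is thus enough to treat one $v_k$ on a unit time interval.

The spectrum of $v_k$ for $P$ lies in $[\lambda,\lambda+L^2/N]$ for some $\lambda\geq N$. It is covered by $O(1+L^2/N)$ unit intervals. Put
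$$m_B=\int_B|\nabla v_k|^2+\lambda^2|v_k|^2.$$
Apply the second result above, with the Cauchy--Schwarz inequality, to $v_k$ and to $\Delta v_k$. Together with Caccioppoli's inequality, this gives
$$m_B\leq C\gamma^6\|v_k\|_{H^1}^2,\qquad\sum_Bm_B\leq C\|v_k\|_{H^1}^2.$$
By H\"older's inequality and \eqref{balls},
$$\int_M|u|_*^2\big(|\nabla v_k|^2+\lambda^2|v_k|^2\big)\leq\Big(\sum_B\sup_B|u|_*^6\Big)^{1/3}\Big(\sum_Bm_B^{3/2}\Big)^{2/3}\leq CLa^2\gamma^2\|v_k\|_{H^1}^2.$$
We integrate in time and use \eqref{a}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cauchy}]
By Duhamel's formula and Minkowski's inequality, it suffices to prove \eqref{tri} for linear solutions of norm $1$ in $H^1$. Decompose them dyadically, and let $c^j_N$ be the $H^1$ norm of the piece of $u_j$ of frequency $N$. Conjugates play no role, so by symmetry we consider $N_1\leq N_2\leq N_3$. After Leibniz's rule, we may estimate either of the first two factors by \eqref{sup}, and the product of the other two by Lemma \ref{bil}.

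For fixed $N_1$ and $N_2$, group all the frequencies $N_3\geq2N_2^2$ into one function. Its contribution is at most $C\tau^{1/4}N_2^{-1/6}$. This is summable over $N_1\leq N_2$.

If $N_2\leq N_3\leq N_2^2$, then $\gamma(N_2,N_3)\leq C(N_2/N_3)^{1/6}$. The geometric mean of the two available bounds is at most
$$C\tau^{1/4}\gamma(N_1,N_3)^{1/2}(N_2/N_3)^{1/12}c^2_{N_2}c^3_{N_3}.$$
The sum of $\gamma(N_1,N_3)^{1/2}$ over $N_1\leq N_3$ is bounded. Schur's lemma then sums over $N_2$ and $N_3$. This proves \eqref{tri}.

The contraction principle in $X_\tau$ gives local existence and continuous dependence, on a time which depends only on the size of the data. The energy identity is legitimate because $|u|^2u\in L^1H^1$ and $\partial_tu\in L^\infty H^{-1}$. It implies \eqref{apriori}, so the solution is global.

For uniqueness we recall the argument of \cite[Theorem 3]{BGT}. Let $u$ be a finite energy solution. Then $F=(i\partial_t+\Delta)u$ belongs to $L^\infty L^2$. Let $u_N$ and $F_N$ be the pieces of frequency $N$. Apply the Strichartz estimate on intervals of length $1/N$, average over the initial time, and sum:
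$$\|u_N\|_{L^2L^6}^2\leq CN\|u_N\|_{L^2L^2}^2+CN^{-1}\|F_N\|_{L^2L^2}^2.$$
So $\sum_NN\|u_N\|_{L^2L^6}^2<\infty$. By Bernstein's inequality and the Cauchy--Schwarz inequality,
$$\|u\|_{L^2([0,t],L^{2q})}^2\leq q\,\epsilon(t)\qquad\text{for }q\geq3,$$
where $\epsilon(t)\to0$ as $t\to0$, independently of $q$.

If $u$ and $\tilde u$ are two solutions with the same data, then $y=\|u-\tilde u\|^2$ satisfies
$$y'\leq C\big(\|u\|_{L^{2q}}^2+\|\tilde u\|_{L^{2q}}^2\big)y^{1-\frac3{2q}}.$$
Hence $y(t)\leq(C\epsilon(t))^{2q/3}$. Letting $q\to\infty$ gives $y=0$ for small $t$. Repeating the argument gives $y=0$ for all $t$.
\end{proof}

\end{document}
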